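\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\mathrm d}
\newcommand{\D}{\mathbf D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\sJ}{\mathsf J}
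\newcommand{\sN}{\mathsf N}
\newcommand{\sH}{\mathsf H}
\newcommand{\bil}{\mathsf b}
\newcommand{\Vnl}{V_{\mathrm{nl}}}
\newcommand{\hm}{L^2\dot H^{-1/2}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\pfstep}[1]{\vspace{.5em}\noindent{\bf #1.} }

\begin{document}

\title[Unconditional GWP of (4+1)-d MKG]{Unconditional global well-posedness of the (4+1)-dimensional Maxwell-Klein-Gordon equation with mass and self-interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy critical Maxwell-Klein-Gordon equation on $\R^{1+4}$ with the potential $\frac{m^2}{2}|\phi|^2+\frac{\lambda}{4}|\phi|^4$. For any mass and any $\lambda\geq0$, finite energy data of arbitrary size give rise to global solutions, and up to gauge there are no other weak solutions of bounded energy. For $\lambda<0$ the same is true below the ground state. When $m=0$ the solutions scatter. The large data theory of Oh--Tataru and Krieger--L\"uhrmann covers $m=\lambda=0$, with uniqueness among limits of smooth solutions. Our main estimate bounds the first two derivatives of their flow, uniformly in time, in terms of the energy.
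\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article strengthens the global well-posedness theorem of Oh and Tataru \cite{OT3} in two ways. We allow a mass and an energy critical self-interaction, and we prove uniqueness among all weak solutions of bounded energy. The equation is set up in Section~\ref{ss:system}, the result (Theorem~\ref{t:main}) is stated in Section~\ref{ss:result}, and earlier work is discussed in Section~\ref{ss:history}. Section~\ref{s:overview} outlines the proof.

\subsection{The Maxwell-Klein-Gordon system with a potential}\label{ss:system}
We give $\R^{1+4}$ the metric $\mathrm{diag}(-1,1,1,1,1)$. For a real 1-form $A$ and a complex function $\phi$, put $\D=\rd+iA$, $F=\ud A$, $\Box_A=\D^\alpha\D_\alpha$ and $J_\alpha=\Im(\bar\phi\D_\alpha\phi)$. Given $m\geq0$ and $\lambda\in\R$, we consider
\begin{equation}\label{MKG}\tag{MKG}
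\rd^\alpha F_{\alpha\beta}=J_\beta,\qquad \Box_A\phi=G(\phi):=m^2\phi+\lambda|\phi|^2\phi .
\end{equation}
The gauge transformations $(A,\phi)\mapsto(A-\ud\chi,e^{i\chi}\phi)$ preserve this system. So does the scaling $(A,\phi)\mapsto\mu(A,\phi)(\mu t,\mu x)$ when $m=0$.

In the Coulomb gauge $\operatorname{div}A_x=0$ we use the unknown
\[
u=(a,p,f,g)=(A_x,\rd_tA_x,\phi,\D_t\phi).
\]
The Gauss equation gives $A_0=\Delta^{-1}\Im(\bar fg)$. With $\cP$ the Leray projection, the evolution equations are
\begin{equation}\label{e:CG}
\begin{aligned}
\rd_ta&=p,&\rd_tp&=\Delta a-\cP\,\Im\big(\bar f(\nabla+ia)f\big),\\
\rd_tf&=g-iA_0f,\quad&\rd_tg&=(\nabla+ia)^2f-iA_0g-G(f).
\end{aligned}
\end{equation}
We abbreviate them as $\rd_tu=V(u)$. The conserved energy is
\begin{gather*}
\cE(u)=\cE_0(u)+\int\frac{m^2}2|f|^2+\frac\lambda4|f|^4\,\ud x,\\
\cE_0(u)=\frac12\int|\nabla a|^2+|p|^2+|\nabla A_0|^2+|(\nabla+ia)f|^2+|g|^2\,\ud x .
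\end{gather*}
Let $\cH$ be the space of $u\in\dot H^1\times L^2\times\dot H^1\times L^2$ with $a,p$ real and divergence free, where $\dot H^1\subset L^4$. Setting $e=p-\nabla A_0$ identifies $\cH$ with the Coulomb data sets $(a,e,f,g)$ of \cite{OT3}. The energy space $\cH_m$ is defined by the norm $\nrm u_{\cH}+m\nrm f_{L^2}$.

\subsection{Statement of the main theorem}\label{ss:result}
Let $\sS=(32\pi^2/3)^{1/2}$ be the best constant in $\sS\nrm h_{L^4}^2\leq\nrm{\nabla h}_{L^2}^2$, and let $\lambda_-=\max\{-\lambda,0\}$. Define
\[
E_\lambda=\frac{\sS^2}{4\lambda_-}\in(0,\infty],\qquad
\cK_E=\big\{u\in\cH_m:\ \cE(u)\leq E,\ \ \lambda_-\nrm f_{L^4}^2<\sS\big\}.
\]
For $\lambda\geq0$ we have $E_\lambda=\infty$, and the sets $\cK_E$ exhaust $\cH_m$.

\begin{definition}
A \emph{weak solution} on an interval $I$ is any $u\in L^\infty_{loc}(I;\cH_m)$ that satisfies \eqref{e:CG} in the sense of distributions. We always take its weakly continuous representative. The solution is \emph{classical} if it is smooth in time with values in $\cH^\infty:=\cH\cap\bigcap_sH^s$.
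\end{definition}

\begin{theorem}[Main Theorem]\label{t:main}
Let $m\geq0$, $\lambda\in\R$ and $0<E<E_\lambda$. There is a continuous flow $\Psi:\R\times\cK_E\to\cK_E$ with the following properties.
\begin{enumerate}
\item (Global existence) Each trajectory $t\mapsto\Psi_tu_0$ is a weak solution with constant energy. It is classical if $u_0\in\cH^\infty$. On every bounded interval $I$,
\begin{equation}\label{e:main}
\nrm\phi_{L^3L^6(I\times\R^4)}^3\leq C(E,\lambda)\,(1+m|I|).
\end{equation}
\item (Unconditional uniqueness) Every weak solution with values in $\cK_E$ is part of a trajectory of $\Psi$. In particular, for $\lambda\geq0$ each $u_0\in\cH_m$ is the initial value of exactly one weak solution.
\item (Scattering) Let $m=0$, and let $\Phi$ denote the flow for $m=\lambda=0$. For each $u_0\in\cK_E$ there are $u_\pm\in\cH$ such that $\nrm{\Psi_tu_0-\Phi_tu_\pm}_{\cH}\to0$ as $t\to\pm\infty$. Hence $\Psi_tu_0$ is asymptotic to solutions of the linear system in \cite[Theorem 4.8]{OT3}.
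\end{enumerate}
\end{theorem}

Part (2) assumes no continuity in time, no energy inequality and no approximation by smooth solutions. The gauge condition can be removed as well.

\begin{corollary}\label{c:gauge}
Let $\lambda\geq0$ and let $I$ be an open interval. Suppose that $A,\phi\in L^2_{loc}(I\times\R^4)$ satisfy $F,\D\phi,m\phi\in L^\infty L^2$ and $\phi\in L^\infty L^4$, and solve \eqref{MKG} in the sense of distributions. Then for some $\chi\in H^1_{loc}$, the pair $(A-\ud\chi,e^{i\chi}\phi)$ is the restriction of a global solution from Theorem~\ref{t:main}.
\end{corollary}

\begin{remark}
For $m=0$ and $\lambda<0$ the threshold is optimal. Real $\phi$ with $A=0$ solve the focusing cubic wave equation, whose ground state $\sqrt{8/|\lambda|}\,(1+|x|^2)^{-1}$ has energy $E_\lambda$. By \cite{DM} there is a solution of that energy, with $\lambda_-\nrm\phi_{L^4}^2<\sS$, which converges to the ground state and does not scatter. In this real case, global existence and scattering below the threshold are due to Kenig and Merle \cite{KM}.
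\end{remark}

\begin{remark}
We do not prove scattering for $m>0$, where our bound \eqref{e:main} grows with $|I|$. Our argument gives no explicit value for $C(E,\lambda)$.
\end{remark}

\subsection{A brief history and broader context}\label{ss:history}
The following lines of work lead to Theorem~\ref{t:main}.

\medskip
{\em 1. The massless equation.} In $3+1$ dimensions the system is subcritical, and global results go back to \cite{EM,KlM}. At critical regularity, small data were treated by Rodnianski--Tao \cite{RT} in high dimensions, and by Krieger--Sterbenz--Tataru \cite{KST} on $\R^{1+4}$ with the help of the trilinear cancellation from \cite{MS}. Large data with $m=\lambda=0$ were handled by Oh--Tataru \cite{OT1,OT2,OT3} and independently by Krieger--L\"uhrmann \cite{KL}, who also bounded the solution in terms of its energy. We use these results as input and do not reprove them.

\medskip
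{\em 2. The mass.} Gavrus \cite{Ga} proved global well-posedness and modified scattering for small data when $m>0$ and $\lambda=0$, and listed the large data case as an open problem. Theorem~\ref{t:main} settles its well-posedness part. The idea of treating a lower order term as a perturbation of a critical flow is familiar from Tao--Visan--Zhang \cite{TVZ}.

\medskip
{\em 3. Unconditional uniqueness.} This was shown for the subcritical system in $3+1$ dimensions by Masmoudi--Nakanishi \cite{MN}. For critical scalar wave equations see \cite{Pl,MP}. In \cite{OT3} uniqueness is asserted among \emph{admissible} solutions, that is, strong limits of classical ones. Chen--Holmer--Shen \cite{CHS} recently proved uniqueness of bounded energy weak solutions of the defocusing energy critical Schr\"odinger equation. Like them, we compare a weak solution with a flow that is Lipschitz in a weak norm, a device used by Bressan \cite{Br} for conservation laws. For $\lambda<0$ we also borrow their idea of starting from a time of almost maximal energy. We know of no earlier unconditional uniqueness result for \eqref{MKG} on $\R^{1+4}$.

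\medskip
{\em 4. Counting concentrations.} Our proof of \eqref{e:main} follows the counting method of Bourgain \cite{Bo}, as adapted to wave equations by Nakanishi \cite{Na1,Na2} and Tao \cite{Ta}. The energy identity in similarity variables is a form of the monotonicity formula of \cite{OT3}, and we exclude self-similar Maxwell fields as in \cite[Section 7]{OT3}. Combining such an identity with a virial identity is in the spirit of Merle--Zaag \cite{MZ}.

\section{Overview of the proof}\label{s:overview}
We let the nonlinear flow $\Phi$ of the equation with $m=\lambda=0$ play the role of a linear propagator.

\subsubsection*{Variations of the flow (Section~\ref{s:var})}
The map $\Phi_t$ is not uniformly continuous on $\cH$, because the contributions of the low frequencies of $A$ to the phase of $\phi$ add up. We show that its first two derivatives are nevertheless bounded in a norm $X$ that measures the variation of $A$ in an $\ell^1$ Besov space. For small energy, Lipschitz dependence on the data of $\phi$ is contained in \cite{KST}. For large energy, interactions of comparable frequencies become small after subdividing time. The remaining ones pass from low to high frequencies, and Gronwall's inequality in the frequency variable controls them.

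\subsubsection*{The potential as a perturbation (Section~\ref{s:pert})}
Nonlinear variation of constants turns these bounds into Strichartz estimates for \eqref{MKG} and its linearization. The whole Cauchy theory then depends only on a bound for $\nrm\phi_{L^3L^6}$.

\subsubsection*{The a-priori bound (Section~\ref{s:apriori})}
A large $L^3L^6$ norm produces many points of concentration. Few of them can be mutually space-like, so many lie on a causal chain. One of these lies in a light cone that carries almost no flux over a long range of scales. In similarity variables the system is a damped wave equation on $\HH^4$, and its decay rules out the concentration.

\subsubsection*{Uniqueness (Section~\ref{s:proof})}
The linearized flow is symplectic. The bound in $X$ therefore dualizes to a bound one derivative below the energy. At that regularity, the frequency truncations of an arbitrary weak solution solve the equation up to errors that tend to zero.

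\section{Preliminaries}\label{s:prelim}
\subsection{Notation}
Implicit constants may depend on $E$ and $\lambda$. We write $\nabla$ for the spatial gradient and $\rd$ for the space-time gradient. The multipliers $P_k$, $Q_j$ and $P^\omega_l$ localize to $|\xi|\approx2^k$, to $||\tau|-|\xi||\approx2^j$, and to an angular cap $\omega$ of size $2^l$. We put $\chi_k=P_k\chi$, $\Pi_n=\sum_{|k|\leq n}P_k$ and $\nrm\chi_{\ell^1Y}=\sum_k\nrm{\chi_k}_Y$. We fix a small absolute constant $\delta>0$, and for a sequence $(c_k)$ we write $\tilde c_k=\sum_{k'}2^{-\delta|k-k'|}c_{k'}$. For $u=(a,p,f,g)$, let
\begin{gather*}
\nrm u_X=\nrm{(\nabla a,p)}_{\ell^1L^2}+\nrm{(\nabla f,g)}_{L^2},\qquad \nrm u_{X_m}=\nrm u_X+m\nrm f_{L^2},\\
\nrm u_{\cH^-}=\nrm{(a,f)}_{L^2}+\nrm{(p,g)}_{\dot H^{-1}} .
\end{gather*}

\subsection{Elementary properties of the system}
Let $\kappa=(1-E/E_\lambda)^{1/2}$. If $\lambda<0$ and $z=\lambda_-\nrm f_{L^4}^2/\sS$, the diamagnetic and Sobolev inequalities give $\cE(u)\geq E_\lambda(2z-z^2)$. When $z\leq1$ they also give $\frac{\lambda_-}4\nrm f_{L^4}^4\leq\frac12\cE_0(u)$. Hence, for every $\lambda$,
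\begin{equation}\label{e:trap}
\lambda_-\nrm f_{L^4}^2\leq(1-\kappa)\sS,\qquad\cE_0(u)+m^2\nrm f_{L^2}^2\leq2E\qquad\text{for }u\in\cK_E .
\end{equation}
Thus $\cK_E$ is bounded in $\cH_m$, and a classical solution cannot leave it.

Let $\Vnl$ be the quadratic and cubic part of $V$. Since $\dot H^1\subset L^4$ and $L^{4/3}\subset\dot H^{-1}$, it is a bounded polynomial map from $\cH$ to $\cH^-$. For an integer $s\geq3$ let $\nrm u_s=\nrm{(a,f)}_{H^s}+\nrm{(p,g)}_{H^{s-1}}$. Then $\Vnl$ is also a bounded polynomial in this norm, and the standard product estimates give
\begin{equation}\label{e:tame}
\nrm{\Vnl(u)}_s\lesssim_s\big(1+\nrm{(a,f,A_0)}_{L^\infty}+\nrm g_{L^4}\big)^2\nrm u_s .
\end{equation}
So \eqref{e:CG} has a local classical flow, smooth in the data, which continues while these norms stay finite.

The vector field $V$ is the Hamiltonian vector field of $\cE$ for the form
\[
\Omega(u_1,u_2)=\int p_1\cdot a_2-a_1\cdot p_2+\Re(g_1\bar f_2-f_1\bar g_2)\,\ud x,\qquad|\Omega(u_1,u_2)|\lesssim\nrm{u_1}_{\cH^-}\nrm{u_2}_{\cH}.
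\]
Hence $\Omega$ is constant along any pair of classical solutions of the linearized equation.

Finally, let $\Psi$ be a classical flow of a vector field $V$, defined for all times on data near a curve $w$ that is Lipschitz in every $H^s$. Differentiating $t'\mapsto\Psi_{t-t'}w(t')$ gives Alekseev's formula \cite{Al}:
\begin{equation}\label{e:Al}
w(t)=\Psi_{t-s}w(s)+\int_s^t\ud\Psi_{t-t'}(w(t'))\big[\rd_tw(t')-V(w(t'))\big]\,\ud t'.
\end{equation}

\subsection{Function spaces}
We use the spaces of \cite[Section 3]{KST} and \cite[Section 3]{OT2}:
\begin{gather*}
N_k=L^1L^2+X_1^{0,-1/2},\qquad N_k^*=L^\infty L^2\cap X_\infty^{0,1/2},\qquad\nrm h_N^2=\sum_k\nrm{h_k}_{N_k}^2,\\
\nrm\chi_{S^1}^2=\sum_k\nrm{\rd\chi_k}_{S_k}^2+\nrm{\Box\chi}_{\hm}^2,\qquad\mathbf N=N\cap\hm .
\end{gather*}
Here $\nrm\chi_{X^{0,b}_r}$ is the $\ell^r$ norm of $2^{bj}\nrm{Q_j\chi}_{L^2L^2}$. Norms on an interval $I$ are defined by restriction. We need the following facts from those references. The $S_k$ norm scales like $L^\infty L^2$, and at unit frequency
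\begin{equation}\label{e:Sk}
\nrm\chi_{N_0^*}+\nrm\chi_{L^2L^6}+\sup_{l<0}\Big(\sum_\omega\nrm{P^\omega_lQ_{<2l}\chi}_{L^2L^6}^2\Big)^{1/2}\lesssim\nrm\chi_{S_0}.
\end{equation}
Multiplication by the indicator function of a time interval is bounded on $S_k$ and on $N_k$. For $t_0\in I$ we have $\nrm{\rd\chi_k}_{S_k[I]}\lesssim\nrm{\rd\chi_k(t_0)}_{L^2}+\nrm{\Box\chi_k}_{N_k[I]}$.

We also use the two Strichartz norms
\[
\nrm\chi_W=\nrm\chi_{L^2\dot B^{1/6}_{6,2}},\qquad\nrm\chi_{W^+}=\nrm{\rd\chi}_{L^2\dot B^{-5/6}_{6,2}},\qquad\nrm\chi_W\lesssim\nrm\chi_{W^+}\lesssim\nrm\chi_{S^1}.
\]
Bernstein's inequality and interpolation give $L^2\dot H^{3/2}\subset W\subset L^2L^8$ and
\begin{equation}\label{e:interp}
\nrm\chi_{L^3L^6}\lesssim\nrm\chi_{L^3\dot B^{1/3}_{4,2}}\lesssim\nrm\chi_W^{2/3}\nrm\chi_{L^\infty\dot H^1}^{1/3}.
\end{equation}
The embeddings $\dot H^{1/2}\subset L^{8/3}$ and $L^{8/5}\subset\dot H^{-1/2}$ will be used without comment.

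\subsection{Results from previous papers}
The first two statements concern the case $m=\lambda=0$.

\begin{theorem}[{\cite[Theorems 1.3, 4.3]{OT3}, \cite[Theorem 1.2]{KL}}]\label{t:Phi}
The admissible solutions form a continuous flow $\Phi:\R\times\cH\to\cH$, which preserves $\cE_0$ and $\cH^\infty$. If $\cE_0(u_0)\leq E$, then the solution obeys $\nrm{(A_x,\phi)}_{S^1(\R)}\leq K(E)<\infty$.
\end{theorem}
The $S^1$ bound is proved in \cite{KL} for a class containing all Schwartz data. It extends to $\cH$ by the continuous dependence in $S^1[I]$, for compact $I$, in \cite[Theorem 4.3]{OT3}.

\begin{theorem}[{\cite[Theorem 5.1]{OT2}}]\label{t:lin}
Let $(A,\phi)$ be an admissible Coulomb solution on $I\ni t_0$ with $\nrm{(A_x,\phi)}_{S^1[I]}\leq K$. If $\Box_A\psi=h$ and $r_k=\nrm{\rd\psi_k(t_0)}_{L^2}+\nrm{h_k}_{\mathbf N[I]}$, then $\nrm{\psi_k}_{S^1[I]}\lesssim_K\tilde r_k$.
\end{theorem}

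The multilinear estimates require some notation. Let
\[
\cN_{il}(\chi,\zeta)=\rd_i\chi\,\rd_l\zeta-\rd_l\chi\,\rd_i\zeta,\qquad\bil_\alpha(\chi,\zeta)=\Im(\bar\chi\rd_\alpha\zeta+\bar\zeta\rd_\alpha\chi).
\]
Summing over repeated indices, we have for divergence free $B_x$
\begin{equation}\label{e:null}
\cP_l(\chi\nabla\zeta)=\Delta^{-1}\rd_i\cN_{il}(\chi,\zeta),\qquad B_x\cdot\nabla\chi=\cN_{il}(\Delta^{-1}\rd_iB_l,\chi).
\end{equation}
For a 1-form $\sJ$ on $I\ni t_0$, let $B=\mathbf B(\sJ)$ solve $\Delta B_0=\sJ_0$ and $\Box B_x=\cP\sJ_x$, with zero Cauchy data for $B_x$ at $t_0$. For a large absolute constant $C_0$, define the seminorms
\[
[B]_j=\sup_{k>j+C_0}\ \sup_\chi\ \nrm{(P_jB^\alpha)\,\rd_\alpha\chi_k}_{N[I]}\big/\nrm{\chi_k}_{S^1[I]} .
\]

\begin{theorem}[{\cite[Sections 4, 12]{KST}; see also \cite[Sections 4, 7, 8]{OT2}}]\label{t:multi}
The following hold on any interval $I\ni t_0$, with no smallness assumption.
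\begin{enumerate}
\item With $k_{\max},k_{\min}$ the largest and smallest of $k,k_1,k_2$,
\[
\nrm{P_k\cN_{il}(\chi_{k_1},\zeta_{k_2})}_N\lesssim2^k2^{-\delta(k_{\max}-k_{\min})}\nrm{\chi_{k_1}}_{S^1}\nrm{\zeta_{k_2}}_{S^1}.
\]
\item If $B_0=0$, $\operatorname{div}B_x=0$ and $\Box B_x=0$, then $[B]_j\lesssim\nrm{P_j\rd B_x(t_0)}_{L^2}$.
\item If $c_k=\nrm{\chi_k}_{S^1}$ and $d_k=\nrm{\zeta_k}_{S^1}$, then $[\mathbf B(\bil(\chi,\zeta))]_j\lesssim\tilde c_j\tilde d_j$.
\end{enumerate}
\end{theorem}
Part (3) is the trilinear estimate, which uses the cancellation between $B_0$ and $B_x$. We shall also need
\begin{equation}\label{e:BJ}
[\mathbf B(\sJ)]_j\lesssim\nrm{P_j\sJ}_{L^1L^2}.
\end{equation}
For $B_x$ this follows from (2), Duhamel's formula and the boundedness of time cutoffs on $N$. For $B_0$ it follows from $\nrm{P_jB_0}_{L^1L^\infty}\lesssim\nrm{P_j\sJ_0}_{L^1L^2}$.

\section{Variations of the massless flow}\label{s:var}
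In this section $m=\lambda=0$. If $v(t)$ has third component $\psi$, we write $\nrm v_{Z[I]}=\nrm v_{L^\infty X[I]}+\nrm\psi_{W[I]}$. Our goal is the following estimate.

\begin{theorem}\label{t:var}
Let $u_0,v_1,v_2\in\cH^\infty$ with $\cE_0(u_0)\leq E$. Then
\[
\nrm{\ud\Phi_t(u_0)v_1}_{Z(\R)}\lesssim\nrm{v_1}_X,\qquad\nrm{\ud^2\Phi_t(u_0)[v_1,v_2]}_{Z(\R)}\lesssim\nrm{v_1}_X\nrm{v_2}_X .
\]
\end{theorem}

Integrate the first bound along the segment from $\Pi_nu_0$ to $\Pi_nu_1$ and let $n\to\infty$. For $u_0,u_1$ in a bounded subset of $\cH$, this gives
\begin{equation}\label{e:Lip}
\sup_{t\in\R}\nrm{\Phi_tu_0-\Phi_tu_1}_X\lesssim\nrm{u_0-u_1}_X .
\end{equation}

\subsection{Estimates that gain from subdividing time}
\begin{lemma}\label{l:gain}
For each $\varepsilon>0$ there is $C_\varepsilon$ such that, on every compact interval $I$,
\begin{equation}\label{e:bi}
\nrm{\cP(\chi\nabla\zeta)}_{\ell^1N}+\nrm{\chi\rd\zeta}_{\hm}+\nrm{\zeta\rd\chi}_{\hm}\leq\big(\varepsilon\nrm\chi_{S^1}+C_\varepsilon\nrm\chi_{W^+}\big)\nrm\zeta_{S^1}.
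\end{equation}
Moreover,
\begin{equation}\label{e:cubic}
\nrm{\chi^1\chi^2\chi^3}_{\ell^1L^1L^2}\lesssim\prod_{i=1}^3\nrm{\chi^i}_W^{2/3}\nrm{\chi^i}_{L^\infty\dot H^1}^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
For $k_1\leq k_2\leq k_3$, H\"older's and Bernstein's inequalities give
\[
\nrm{P_k(\chi^1_{k_1}\chi^2_{k_2}\chi^3_{k_3})}_{L^2}\lesssim2^{\min\{k,k_1\}}\prod_i\nrm{\chi^i_{k_i}}_{L^4}.
\]
The sum over $k\leq k_3+3$ is $\lesssim(1+k_3-k_1)2^{-(k_3-k_1)/3}\prod_i2^{k_i/3}\nrm{\chi^i_{k_i}}_{L^4}$. Summing in the $k_i$ and using \eqref{e:interp}, we get \eqref{e:cubic}.

In \eqref{e:bi}, let $k,k_1,k_2$ be the frequencies of the output, of $\chi$ and of $\zeta$. Each dyadic piece is $\lesssim2^{-\delta(k_{\max}-k_{\min})}\nrm{\chi_{k_1}}_{S^1}\nrm{\zeta_{k_2}}_{S^1}$. For the first term this is Theorem~\ref{t:multi}(1). For the other two, put the input of lower frequency in $L^2L^\infty$ and the other in $L^\infty L^2$; if $k=k_{\min}$, use instead $L^2L^6\times L^\infty L^2$ and Bernstein's inequality. So the pieces with $k_{\max}-k_{\min}>\nu$ are acceptable once $\nu=\nu(\varepsilon)$ is large.

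By scaling and Cauchy--Schwarz, it remains to treat one piece in which all three frequencies are $\approx_\nu1$. We drop the frequency subscripts and let constants depend on $\nu$. The last two terms in \eqref{e:bi} are $\lesssim\nrm\chi_{W^+}\nrm\zeta_{S^1}$, by $L^2L^\infty\times L^\infty L^2$. For the first term, replace $\chi$ by $1_I\chi$ and set $\Lambda(\chi,\zeta,w)=\iint\cN_{il}(\chi,\zeta)w$. By duality and Young's inequality it suffices to show, for all large $n$,
\begin{equation}\label{e:Lam}
|\Lambda(\chi,\zeta,w)|\lesssim\big(2^{-n/4}\nrm\chi_{S_0}+C_n\nrm\chi_{S_0}^{1/2}\nrm\chi_{L^2L^6}^{1/2}\big)\nrm\zeta_{S_0}\nrm w_{N_0^*}.
\end{equation}

If $w$ or $\zeta$ has modulation $\geq2^{-n}$, put that factor in $L^2L^2$, the other in $L^\infty L^2$, and $\chi$ in $L^2L^\infty$. If only $\chi$ has modulation $\geq2^{-n}$, put it in $L^2L^3$ by interpolating between $L^2L^2$ and $L^2L^6$, and put $Q_{<-n}\zeta$ in $L^2L^6$. These contributions are bounded by the second term in \eqref{e:Lam}.

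Now suppose that the largest of the three modulations is $2^j$ with $j<-n$. Then the frequencies of $\chi$ and $\zeta$ are parallel or antiparallel up to an angle $O(2^{j/2})$. Decompose $\chi$ and $\zeta$ into caps of that size. The sum over caps is diagonal, and the null form gains $2^{j/2}$. The factor with modulation $2^j$ goes in $L^2L^2$, at a cost of $2^{-j/2}$. At least one of $\chi,\zeta$ remains, and we put it in $\ell^2_\omega L^2L^\infty$. By \eqref{e:Sk} and Bernstein's inequality on a cap, this gains $(2^{3j/2})^{1/6}=2^{j/4}$. The third factor goes in $L^\infty L^2$, the caps being summed at fixed time by Cauchy--Schwarz. Summing $2^{j/4}$ over $j<-n$ proves \eqref{e:Lam}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:var}}
By polarization we may take $v_1=v_2=v$, with $\nrm v_X<\infty$. Let $u=\Phi_t(u_0+\theta v)$, and let primes denote $\theta$-derivatives at $\theta=0$. For a 1-form $B$ set
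\[
\nrm B_{\cB}=\nrm{B_x}_{S^1}+\nrm{\rd B_0}_{L^2\dot H^{1/2}},\qquad\text{so that}\quad\nrm B_W\lesssim\nrm B_{\cB}.
\]
Since $\Delta A_0=J_0$, $\Delta\rd_tA_0=\operatorname{div}J_x$ and $\nrm J_{L^2L^{8/5}}\lesssim\nrm\phi_{L^2L^8}$, Theorem~\ref{t:Phi} gives
\[
\nrm\phi_{S^1}+\nrm A_{\cB}+\nrm A_{L^\infty\dot H^1}\lesssim1 .
\]
For any $\eta>0$ we can therefore split $\R$ into $O_\eta(1)$ intervals on which $\nrm\phi_{W^+}\leq\eta$. Let $I$ be a compact subinterval of one of them, and let $t_0\in I$. All norms below are taken on $I$. We treat two cases together, the second after the first:
\[
(B,\psi)=(A',\phi'),\quad M_0=\nrm{u'(t_0)}_X;\qquad\quad(B,\psi)=(A'',\phi''),\quad M_0=\nrm{u''(t_0)}_X+\nrm{u'(t_0)}_X^2 .
\]
The quantity $M=\nrm\psi_{S^1}+\nrm B_{\cB}+\nrm{B_0}_{L^\infty\dot H^1}$ is finite because the solutions are classical. We claim that for $\eta=\eta(E)$ small,
\begin{equation}\label{e:claim}
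M+\nrm{\rd B_x}_{\ell^1L^\infty L^2}+\sum_j[B]_j\lesssim M_0 .
\end{equation}
Differentiating $\rd_t\phi=g-iA_0\phi$ and $\Delta A_0=\Im(\bar\phi g)$ in $\theta$ shows that $\nrm{\rd\psi(t_0)}_{L^2}\lesssim M_0$. It also shows that \eqref{e:claim} controls the $Z[I]$ norm of $u'$, respectively $u''$. So the theorem follows by iterating \eqref{e:claim} over the intervals.

\pfstep{Step 1: The equations}
We have $\Box B_x=\cP\sJ_x$, $\Delta B_0=\sJ_0$ and $\Delta\rd_tB_0=\operatorname{div}\sJ_x$, together with
\begin{gather*}
\sJ=\bil(\phi,\psi)+2A\,\Re(\bar\phi\psi)+B|\phi|^2+\sJ^\sharp,\qquad\Box_A\psi=-\cD_B\phi+h^\sharp,\\
\cD_B:=2iB^\alpha\rd_\alpha-i\rd_tB_0-2A^\alpha B_\alpha .
\end{gather*}
In the first case $\sJ^\sharp=0$ and $h^\sharp=0$. In the second,
\[
\sJ^\sharp=\bil(\phi',\phi')+4A'\,\Re(\bar\phi\phi')+2A|\phi'|^2,\qquad h^\sharp=-2\cD_{A'}\phi'+2(A')^\alpha A'_\alpha\phi .
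\]
These terms are quadratic in $(A',\phi')$, for which \eqref{e:claim} is then known.

\pfstep{Step 2: The Maxwell field}
Let $o_\eta(1)$ denote a quantity that tends to zero with $\eta$. Apply \eqref{e:bi} to the quadratic terms of $\sJ$, noting that $\cP(\zeta\nabla\chi)=-\cP(\chi\nabla\zeta)$. Apply \eqref{e:cubic} and $L^2L^8\cdot L^\infty L^4\cdot L^\infty L^4\subset L^2L^{8/5}$ to the cubic terms. Every term outside $\sJ^\sharp$ contains a factor $\phi$, so
\begin{equation}\label{e:B}
\nrm B_{\cB}+\nrm{\rd B_x}_{\ell^1L^\infty L^2}\lesssim M_0+o_\eta(1)M .
\end{equation}
The operator $-\Delta+|\phi|^2$ is coercive on $\dot H^1$, and $\sJ_0-B_0|\phi|^2$ is bounded in $L^\infty L^{4/3}$ by $C(\nrm\psi_{S^1}+M_0)$. Hence
\begin{equation}\label{e:B0}
\nrm{B_0}_{L^\infty\dot H^1}\lesssim\nrm\psi_{S^1}+M_0 .
\end{equation}
Write $B$ as a free wave plus $\mathbf B(\sJ)$, and let $c_k=\nrm{\phi_k}_{S^1}$ and $d_k=\nrm{\psi_k}_{S^1}$. Theorem~\ref{t:multi}(2),(3), \eqref{e:BJ} and \eqref{e:cubic} give
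\begin{equation}\label{e:Bj}
[B]_j\lesssim\tilde c_j\tilde d_j+\beta_j,\qquad\sum_j\beta_j\lesssim M_0+o_\eta(1)M .
\end{equation}
Summing the free part here is where the $\ell^1$ structure of $X$ is needed.

\pfstep{Step 3: The operator $\cD_B$}
For a frequency gap $\nu>C_0$ we have
\begin{equation}\label{e:DB}
\Big\Vert\cD_B\chi-2i\sum_{j<k-\nu}(P_jB^\alpha)\rd_\alpha\chi_k\Big\Vert_N+\nrm{\cD_B\chi}_{\hm}\lesssim_\nu\nrm B_{\cB}\nrm\chi_{S^1}.
\end{equation}
Indeed, H\"older's inequality bounds $\cD_B\chi$ in $L^2L^{8/5}$, using $B\in L^2L^8$ and $\rd_tB_0\in L^2L^{8/3}$. With $\chi\in L^2L^8$, it also bounds $\rd_tB_0\,\chi$ and $A^\alpha B_\alpha\chi$ in $L^1L^2$. The terms $P_jB_x\cdot\nabla\chi_k$ with $j\geq k-\nu$ are summable in $N$ by \eqref{e:null} and Theorem~\ref{t:multi}(1). Finally, $L^2L^2\times L^2L^\infty$ gives
\[
\nrm{P_jB_0\,\rd_t\chi_k}_{L^1L^2}\lesssim2^{\frac32(k-j)}\nrm{P_jB_0}_{L^2\dot H^{3/2}}\nrm{\chi_k}_{S^1},
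\]
which is summable over $j\geq k-\nu$.

In particular $\nrm{\cD_B\chi}_{\mathbf N}\lesssim(\nrm B_{\cB}+\sum_j[B]_j)\nrm\chi_{S^1}$. Applying this to $A'$, and H\"older's inequality to the cubic term, we get $\nrm{h^\sharp}_{\mathbf N}\lesssim M_0$.

\pfstep{Step 4: Gronwall's inequality in frequency}
Let $\Sigma_k=\sum_{j<k}\tilde c_j\tilde d_j$, so that $\Sigma_\infty\lesssim M$. By \eqref{e:B}, \eqref{e:Bj} and \eqref{e:DB},
\[
\nrm{\rd\psi_k(t_0)}_{L^2}+\nrm{P_k\Box_A\psi}_{\mathbf N}\lesssim r_k+\tilde c_k\Sigma_{k-\nu+3},\qquad\nrm r_{\ell^2}\leq C_\nu\big(M_0+o_\eta(1)M\big).
\]
The implicit constants here and below do not depend on $\nu$. Theorem~\ref{t:lin} yields
\[
\tilde d_k\lesssim\sum_{k'}2^{-\delta|k-k'|/2}\big(r_{k'}+\tilde c_{k'}\Sigma_{k'-\nu+3}\big).
\]
If $k'\leq k+\nu-3$, then $\Sigma_{k'-\nu+3}\leq\Sigma_k$. Otherwise we use $\Sigma_\infty\lesssim M$ and extract a factor $2^{-\delta\nu/4}$ from the kernel. Thus
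\[
\tilde d_k\leq\varrho_k+\gamma_k\Sigma_k,\qquad\nrm\gamma_{\ell^2}\lesssim1,\qquad\nrm\varrho_{\ell^2}\lesssim\nrm r_{\ell^2}+2^{-\delta\nu/4}M .
\]
It follows that $\Sigma_{k+1}\leq(1+\tilde c_k\gamma_k)\Sigma_k+\tilde c_k\varrho_k$. Since $\Sigma_k\to0$ as $k\to-\infty$,
\[
\Sigma_\infty\leq\exp\Big(\sum_k\tilde c_k\gamma_k\Big)\sum_k\tilde c_k\varrho_k\lesssim\nrm\varrho_{\ell^2}.
\]
Hence $\nrm\psi_{S^1}\lesssim\nrm\varrho_{\ell^2}$. Together with \eqref{e:B} and \eqref{e:B0}, this gives
\[
M\lesssim C_\nu\big(M_0+o_\eta(1)M\big)+2^{-\delta\nu/4}M .
\]
Choosing $\nu$ large and then $\eta$ small, we get $M\lesssim M_0$. Now \eqref{e:B} and \eqref{e:Bj} imply \eqref{e:claim}. \qed

\section{The potential as a perturbation}\label{s:pert}
We return to general $m$ and $\lambda$, and fix $E<E_\lambda$.

\begin{proposition}\label{p:pert}
Let $u$ be a classical solution with values in $\cK_E$ on a bounded interval $I\ni t_0$, and suppose that $m|I|+\nrm\phi_{L^3L^6[I]}\leq R$. Then:
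\begin{enumerate}
\item $\nrm\phi_{W[I]}\lesssim_R1$.
\item Each classical solution $v$ of the linearized equation, with third component $\psi$, obeys
\[
\nrm v_{L^\infty X_m[I]}+\nrm\psi_{W[I]}\lesssim_R\nrm{v(t_0)}_{X_m}.
\]
\item $u$ continues as a classical solution past the endpoints of $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathbf G(u)=(0,0,0,-G(f))$, so that $\nrm{\mathbf G(u)}_X=\nrm{G(f)}_{L^2}$. By \eqref{e:Al},
\begin{equation}\label{e:Duh}
u(t)=\Phi_{t-t_0}u(t_0)+\int_{t_0}^t\ud\Phi_{t-s}(u(s))\,\mathbf G(u(s))\,\ud s .
\end{equation}
By \eqref{e:trap}, $\cE_0(u(s))\leq2E$ and $\nrm{G(\phi)}_{L^1L^2}\lesssim m|I|+\nrm\phi_{L^3L^6}^3$. Theorems~\ref{t:Phi} and \ref{t:var} and Minkowski's inequality now give (1).

For (2), differentiate \eqref{e:Duh} with respect to the data:
\[
v(t)=\ud\Phi_{t-t_0}(u(t_0))v(t_0)+\int_{t_0}^t\Big(\ud^2\Phi_{t-s}(u)[v,\mathbf G(u)]+\ud\Phi_{t-s}(u)\,\ud\mathbf G(u)v\Big)(s)\,\ud s .
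\]
By Theorem~\ref{t:var},
\[
\nrm v_Z\lesssim\nrm{v(t_0)}_X+\nrm{G(\phi)}_{L^1L^2}\nrm v_{L^\infty X}+m^2|I|\,\nrm\psi_{L^\infty L^2}+\nrm\phi_{L^3L^6}^2\nrm\psi_{L^3L^6}.
\]
We have $\nrm\psi_{L^3L^6}\lesssim\nrm v_Z$ by \eqref{e:interp}. Also $\nrm{\rd_t\psi}_{L^2}\lesssim\nrm v_X$, so
\[
m\nrm\psi_{L^\infty L^2}\leq m\nrm{\psi(t_0)}_{L^2}+Cm|I|\,\nrm v_Z .
\]
These norms are finite on compact subintervals if $v(t_0)\in X$, since the linearized current lies in $L^1_x\cap L^2_x$. If $R$ is small we can absorb the terms on the right and obtain (2). In general we split $I$ into $O_R(1)$ intervals on which this smallness holds.

For (3), apply (2) to $v=\rd_ju$ for $j=1,\dots,4$. This bounds $\nabla u$ in $L^\infty X$ and $\nabla\phi$ in $L^2L^8$. Therefore $a\in L^\infty L^\infty$, $g\in L^\infty L^4$ and $f\in L^2L^\infty\cap L^\infty L^{12}$. Then $\bar fg\in L^\infty(L^{4/3}\cap L^3)$, so $A_0\in L^\infty L^\infty$. Now \eqref{e:tame} and Gronwall's inequality bound every norm $\nrm u_s$ on $I$.
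\end{proof}

\section{A-priori space-time bounds}\label{s:apriori}
This section proves the following theorem.

\begin{theorem}\label{t:apriori}
Classical solutions with data in $\cK_E$ are global and obey \eqref{e:main}.
\end{theorem}

Until the end of the section we assume that $m=0$, and that $u$ is a classical solution with values in $\cK_E$ on a compact interval $I$. We first state the two main steps and defer their proofs.

\begin{definition}
A \emph{$c$-core} in $I$ is a triple $(t_*,x_*,r)$ with $[t_*-r,t_*+r]\subseteq I$ such that
\[
\inf_{|t-t_*|\leq r}|\phi(t,x)|\geq c/r
\]
for all $x\in B_r(x_*)$ outside a set of measure $|B_r|/32$.
\end{definition}

\begin{lemma}\label{l:core}
There is $c=c(E,\lambda)>0$ such that every interval $I'\subseteq I$ with $\nrm\phi_{L^3L^6[I']}=1$ contains a $c$-core.
\end{lemma}

Let $\cQ$ be the energy-momentum tensor without the potential term,
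\[
\cQ_{\alpha\beta}=F_\alpha{}^\gamma F_{\beta\gamma}+\Re(\D_\alpha\phi\overline{\D_\beta\phi})-\mathbf m_{\alpha\beta}\big(\tfrac14F_{\gamma\mu}F^{\gamma\mu}+\tfrac12\D^\gamma\phi\overline{\D_\gamma\phi}\big),
\]
where $\mathbf m$ is the metric. For the forward cone with vertex $(t_0,x_0)$ and radial field $\rd_r$, define the positive, scale invariant flux
\[
\mathcal F[d_1,d_2]=\int_{d_1\leq|x-x_0|\leq d_2}\big(\cQ(\rd_t,\rd_t+\rd_r)+|\phi|^4\big)(t_0+|x-x_0|,x)\,\ud x .
\]

\begin{proposition}\label{p:nocore}
For each $c>0$ there is $\epsilon=\epsilon(c,E,\lambda)\in(0,1)$ with the following property. If $[t_0,t_0+d/\epsilon]\subseteq I$ and $\mathcal F[\epsilon d,d/\epsilon]\leq\epsilon$, then there is no $c$-core $(t_0+d,x_*,r)$ with $|x_*-x_0|\leq d$ and $r\leq d$.
\end{proposition}

\subsection{Energy on achronal graphs}
For a 1-Lipschitz function $T:\R^4\to I$, put
\[
h_T(x)=|\phi(T(x),x)|,\qquad\cE_0[T]=\int\cQ(\rd_t,\rd_t+\nabla T\cdot\nabla)(T(x),x)\,\ud x .
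\]
Local conservation of energy gives $\cE_0[T]+\frac\lambda4\nrm{h_T}_{L^4}^4=\cE(u)$. The Maxwell part of the integrand is non-negative, and the scalar part equals
\[
\tfrac12|\D_x\phi+\nabla T\,\D_t\phi|^2+\tfrac12(1-|\nabla T|^2)|\D_t\phi|^2\ \geq\ \tfrac12|\nabla h_T|^2 .
\]
The norm $\nrm{h_T}_{L^4}$ varies continuously when $T$ is deformed linearly to a constant. So the argument for \eqref{e:trap} gives, for either sign of $\lambda$,
\begin{equation}\label{e:graph}
\tfrac12\nrm{\nabla h_T}_{L^2}^2\leq\cE_0[T]\leq2E,\qquad\nrm{h_T}_{L^4}\lesssim1,\qquad\lambda_-\nrm{h_T}_{L^4}^2\leq(1-\kappa)\sS .
\end{equation}
In particular, the total flux $\mathcal F$ through the part of any cone lying over $I$ is $O(1)$.

\subsection{Proof of Lemma~\ref{l:core}}
We have $\nrm{P_{<k_0}\phi}_{L^3L^6[I']}\lesssim(2^{k_0}|I'|)^{1/3}$. So we can choose $k_0$ with $2^{k_0}|I'|\approx1$ for which this norm is at most $\frac12$. Let $\beta=\sup_{k\geq k_0}2^{-k}\nrm{\phi_k}_{L^\infty L^\infty[I']}$. At each time, and for $k\geq k_0$,
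\[
\nrm{\phi_k}_{L^6}\lesssim\min\big\{2^{-k/6}\nrm\phi_{\dot B^{1/6}_{6,2}},\ 2^{k/3}\beta^{2/3}\big\}.
\]
Summing in $k$ and integrating in time gives $1\lesssim\nrm\phi_{W[I']}^2\beta^{2/3}$. Thus $\beta\gtrsim1$ by Proposition~\ref{p:pert}(1).

After rescaling, $|P_0\phi(t_*,x_0)|\gtrsim1$ at some point, and $|I'|\gtrsim1$. Since $|\rd_tP_0\phi|\lesssim1$, we may take $t_*$ at distance $\gtrsim1$ from the endpoints of $I'$. The kernel of $P_0$ is a Schwartz function and $\phi(t_*)$ is bounded in $L^4$. Hence for some $c_1\gtrsim1$ the set $U=\{x:|\phi(t_*,x)|\geq2c_1\}$ has measure $\gtrsim1$. For small $r$ and $|z|\leq r$, let
\[
\mathrm{osc}(x,z)=\sup_{|t-t_*|\leq r}|\phi(t,x+z)-\phi(t_*,x)| .
\]
Then $\nrm{\mathrm{osc}(\cdot,z)}_{L^2}\lesssim r\nrm{\rd\phi}_{L^\infty L^2}\lesssim r$. So there is $x_*\in U$ for which the mean of $\mathrm{osc}(x_*,z)^2$ over $z\in B_r$ is $O(r^2)$. For small $r=r(E,\lambda)$, Chebyshev's inequality shows that $(t_*,x_*,r)$ is a $c_1r$-core. \qed

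\subsection{Proof of Proposition~\ref{p:nocore}}
Suppose that there is a sequence of counterexamples with $\epsilon\to0$; we suppress its index. Let $L\to\infty$ so slowly that $C(L)\epsilon^{1/4}\to0$ for each of the finitely many functions $C(L)$ arising below. By scaling and translation, assume that $(t_0,x_0)=(1,0)$ and $d=e^L$.

\pfstep{Step 1: Similarity variables}
Write $(t,x)=e^\tau(\cosh y,\omega\sinh y)$ with $(y,\omega)\in\HH^4$. The solid cone with vertex $(1,0)$ becomes $\{y\leq\tau\}$. We work in the range $1\leq\tau\leq L+1$, and all $o(1)$ terms are uniform in $\tau$. Put $\varphi=e^\tau\phi$ and $F=\ud\tau\wedge\sE+\sB$, with $\sE,\sB$ forms on $\HH^4$. With norms and indices referring to $\HH^4$, the equations imply
\begin{equation}\label{e:sim}
\begin{gathered}
\rd_\tau\sB=\ud\sE,\qquad\ud\sB=0,\qquad(\rd_\tau+1)\sE_b=\nabla^a\sB_{ab}-\Im(\bar\varphi\D_b\varphi),\\
\D_\tau^2\varphi+\D_\tau\varphi=\D^a\D_a\varphi+2\varphi-\lambda|\varphi|^2\varphi .
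\end{gathered}
\end{equation}
Let $\int_\tau$ denote the integral over the ball $\{y\leq\tau\}\subset\HH^4$ at time $\tau$. This ball is part of the graph of $T_\tau=\min\{(e^{2\tau}+|x|^2)^{1/2},\max I\}$, on which $\ud x=e^{4\tau}\cosh y\,\ud\mathrm{vol}_{\HH^4}$. The Maxwell part of $e^{4\tau}\cQ(\rd_t,e^{-\tau}\rd_\tau)$ is $\frac12\cosh y\,(|\sE|^2+|\sB|^2)-\sinh y\,\sB_{yb}\sE^b$. Consequently
\begin{equation}\label{e:hyp}
\int_\tau|\varphi|^4\leq\nrm{h_{T_\tau}}_{L^4}^4,\qquad\int_\tau\cosh y\,(|\sB|-|\sE|)^2\leq2\cE_0[T_\tau]\leq4E .
\end{equation}

The lateral boundary $\Gamma=\{y=\tau,\ 1\leq\tau\leq L+1\}$ lies in the part of the cone where the flux is at most $\epsilon$. So the components of $F$ and $\D\varphi$ tangent to $\Gamma$ are $o(1)$ in $L^2(\Gamma)$, and $|\varphi|$ is $o(1)$ in $H^1\cap L^4(\Gamma)$. By the trace theorem, $|\varphi(\tau)|$ extends from $\{y\leq\tau\}$ to a function $\Theta_\tau$ on $\HH^4$, supported in $\{y\leq\tau+1\}$, with
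\begin{equation}\label{e:ext}
\nrm{\Theta_\tau}_{H^1(y>\tau)}\leq C(L)\epsilon^{1/4}=o(1).
\end{equation}

\pfstep{Step 2: Coercivity}
For compactly supported $\Theta\in H^1(\HH^4)$,
\[
\int|\nabla\Theta|^2\geq\frac94\int\Theta^2,\qquad\int|\nabla\Theta|^2-2\Theta^2\geq\sS\nrm\Theta_{L^4}^2 .
\]
The first is McKean's inequality \cite{Mc}. The second is the Euclidean Sobolev inequality, transferred by the conformal equivalence of $\HH^4$ with the unit ball. Let $q(\tau)=\int_\tau|\D_{\HH}\varphi|^2-2|\varphi|^2$. Applying both to $\Theta_\tau$ and using the diamagnetic inequality,
\[
q\geq\frac19\int_\tau|\D_{\HH}\varphi|^2-o(1),\qquad q\geq\frac14\int_\tau|\varphi|^2-o(1),\qquad q\geq\sS\Big(\int_\tau|\varphi|^4\Big)^{1/2}-o(1).
\]
By \eqref{e:graph} and \eqref{e:hyp}, $\lambda_-\int_\tau|\varphi|^4\leq(1-\kappa)q+o(1)$, and so
\begin{equation}\label{e:coer}
\int_\tau|\D_{\HH}\varphi|^2+|\varphi|^2+|\varphi|^4\lesssim q-\lambda_-\int_\tau|\varphi|^4+o(1).
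\end{equation}
Define
\begin{align*}
\sH(\tau)&=\frac12q+\int_\tau\frac12\big(|\sE|^2+|\sB|^2+|\D_\tau\varphi|^2\big)+\frac\lambda4|\varphi|^4,\\
\sN(\tau)&=\int_\tau|\sE|^2+|\sB|^2+|\D_\tau\varphi|^2+|\D_{\HH}\varphi|^2+|\varphi|^2+|\varphi|^4 .
\end{align*}
Then $\sH\leq C\sN$ and $\sN\leq C\sH+o(1)$. Also $\sN(1)\lesssim1$ by \eqref{e:graph}.

\pfstep{Step 3: Energy and virial identities}
For $\tau_1\leq\tau_2$, the equations \eqref{e:sim} give
\begin{gather}
\sH(\tau_2)+\int_{\tau_1}^{\tau_2}\!\!\int_\tau|\sE|^2+|\D_\tau\varphi|^2\,\ud\tau=\sH(\tau_1)+o(1),\label{e:mono}\\
\Big[\int_\tau\Re(\bar\varphi\D_\tau\varphi)+\frac12|\varphi|^2\Big]_{\tau_1}^{\tau_2}=\int_{\tau_1}^{\tau_2}\Big(\int_\tau\big(|\D_\tau\varphi|^2-\lambda|\varphi|^4\big)-q\Big)\ud\tau+o(1).\label{e:vir}
\end{gather}
The errors are the boundary integrals over $\Gamma$. With $\mathsf a,\mathsf a'$ running over an orthonormal frame of the sphere, the integrand for \eqref{e:mono} is
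\[
\frac12\Big(|(\D_\tau+\D_y)\varphi|^2+\sE_y^2+\sum_{\mathsf a}\big(|\D_{\mathsf a}\varphi|^2+(\sE_{\mathsf a}+\sB_{y\mathsf a})^2\big)+\sum_{\mathsf a<\mathsf a'}\sB_{\mathsf a\mathsf a'}^2\Big)-|\varphi|^2+\frac\lambda4|\varphi|^4 .
\]
For \eqref{e:vir} it is $\Re(\bar\varphi(\D_\tau+\D_y)\varphi)+\frac12|\varphi|^2$. Both involve only components tangent to $\Gamma$, so their integrals are indeed $o(1)$.

From \eqref{e:mono} we get $\sN\lesssim1$, and a bound for the dissipation integral. Then \eqref{e:vir} and \eqref{e:coer} give $\int_1^{L+1}(\sN-\int_\tau|\sB|^2)\,\ud\tau\lesssim1$. By the pigeonhole principle there is $\sigma\in[L/8,L/4]$ with
\begin{equation}\label{e:pig}
\int_{|\tau-\sigma|\leq\sqrt L}\Big(\sN-\int_\tau|\sB|^2\Big)\ud\tau\lesssim L^{-1/2}.
\end{equation}

\pfstep{Step 4: The magnetic field}
In this step we rescale the solutions by $e^\sigma$, which translates $\sigma$ to $0$. The regions in \eqref{e:pig} then exhaust the open cone $\{|x|<t\}$. There $\sE$ and $\D\phi$ tend to zero in $L^2_{loc}$. The Coulomb gauge bounds $A$ in $H^1_{loc}$, and bounds $A$ and $\phi$ in $L^\infty L^4$. So along a subsequence $A$ converges strongly and $F$ weakly in $L^2_{loc}$, while $J$ and $A^\beta J_\beta$ tend to zero in $L^1_{loc}$.

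By \eqref{e:sim}, the weak limit $\sB^\infty$ is independent of $\tau$, closed and co-closed. By \eqref{e:hyp}, $\int\cosh y\,|\sB^\infty|^2<\infty$. These conditions are conformally invariant for 2-forms in four dimensions. In the ball model $\sB^\infty$ thus has harmonic components, and $\int(1-|z|^2)^{-1}|\sB^\infty|^2\,\ud z<\infty$. The spherical means of $|\sB^\infty|^2$ are non-decreasing, so $\sB^\infty=0$. Hence $F\rightharpoonup0$.

For a test function $\chi$ supported in the open cone, it follows that
\[
\iint\chi F^{\alpha\beta}F_{\alpha\beta}=-2\iint\big(\rd_\alpha\chi\,F^{\alpha\beta}+\chi J^\beta\big)A_\beta\to0 .
\]
Since $F^{\alpha\beta}F_{\alpha\beta}=2e^{-4\tau}(|\sB|^2-|\sE|^2)$, we conclude that $\sB\to0$ strongly in $L^2_{loc}$. For the tails, \eqref{e:hyp} gives
\[
\int_{Y\leq y\leq\tau}|\sB|^2\leq2\int_\tau|\sE|^2+\frac{8E}{\cosh Y}\qquad\text{for every }Y .
\]
Undoing the rescaling, we obtain $\int_\sigma^{\sigma+1}\sN\,\ud\tau\to0$. By \eqref{e:mono}, $\sN(\tau)\to0$ uniformly for $\tau\in[L/2,L+1]$.

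\pfstep{Step 5: Conclusion}
The center $(1+d,x_*)$ of the core lies on the hyperboloid with $e^{2\tau}=(1+d)^2-|x_*|^2$, and this $\tau$ belongs to $[L/2,L+1]$. Define $h$ on $\R^4$ by $h(e^\tau\omega\sinh y)=e^{-\tau}\Theta_\tau(y,\omega)$. It equals $h_{T_\tau}$ for $|x|\leq(e^{2\tau}-1)/2$, and in particular on $B_d(0)$. By \eqref{e:graph} and \eqref{e:ext}, $\nrm{\nabla h}_{L^2}\lesssim1$. On the other hand,
\[
\nrm{\rd_rh}_{L^2(\R^4)}^2=\int_{\HH^4}\frac{|\rd_y\Theta_\tau|^2}{\cosh y}\leq\sN(\tau)+o(1)\to0 .
\]
We now use the inequality
\[
\nrm h_{L^4}\lesssim\nrm{\rd_rh}_{L^2}^{1/4}\nrm{\nabla h}_{L^2}^{3/4}.
\]
To see it, set $w(s,\omega)=e^sh(e^s\omega)$ on $\R\times\mathbb S^3$. Then $\nrm{\rd_rh}_{L^2}^2=\nrm{\rd_sw}_{L^2}^2+\nrm w_{L^2}^2$ and $\nrm{\nabla h}_{L^2}=\nrm w_{H^1}$, and one applies $\nrm w_{L^4}\lesssim\prod_j\nrm{\rd_jw}_{L^2}^{1/4}$ in charts of $\mathbb S^3$. Thus $\nrm h_{L^4}\to0$.

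However, $B_r(x_*)\cap B_d(0)$ contains a ball of radius $r/2$, and $|T_\tau-(1+d)|\leq r$ there. By the definition of a core, $h\geq c/r$ on at least half of this ball. So $\nrm h_{L^4}\gtrsim c$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{t:apriori}}
Let $m=0$, and suppose that $\nrm\phi_{L^3L^6[I]}^3\geq n$. Lemma~\ref{l:core} gives $n$ $c$-cores $(t_j,x_j,r_j)$ with $|t_i-t_j|\geq r_i+r_j$ for $i\neq j$. Order their centers by causality.

Consider an antichain, so that $|x_i-x_j|>|t_i-t_j|$ for its distinct members. Their balls $B_{r_j}(x_j)$ are disjoint, and there is a 1-Lipschitz function $T:\R^4\to I$ with $T(x_j)=t_j$. Each ball contributes $\gtrsim c^4$ to $\nrm{h_T}_{L^4}^4$. By \eqref{e:graph} the antichain has $O(1)$ elements. Dilworth's theorem then gives a chain of $\gtrsim n$ cores, and we discard the others.

Take $\epsilon$ from Proposition~\ref{p:nocore}, and a large integer $M$. If $n$ is large in terms of $\epsilon$ and $M$, repeated subdivision gives intervals $K_0\supset\dots\supset K_M$ with $|K_{i+1}|\leq\frac12\epsilon^2|K_i|$, each the convex hull of at least two of the times $t_j$. Take as vertex the center $(t_0,x_0)$ of a core whose time lies in $K_M$. Let $d_i$ be the distance from $t_0$ to the farther endpoint of $K_i$. Then $0<d_{i+1}\leq\epsilon^2d_i$.

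Reversing time if necessary, at least $M/2$ of these endpoints lie to the future of $t_0$. Omit the farthest one. For the others, $t_0+d_i/\epsilon\in I$, and the ranges $[\epsilon d_i,d_i/\epsilon]$ do not overlap. The total flux is $O(1)$, so for large $M=M(\epsilon,E,\lambda)$ one of these ranges carries flux at most $\epsilon$. The core at time $t_0+d_i$ is centered in the cone and has radius at most $d_i$. This contradicts Proposition~\ref{p:nocore}. Hence $n\lesssim1$, and Proposition~\ref{p:pert}(3) proves the theorem for $m=0$.

Now let $m>0$, and let $\Psi^0$ be the classical flow with the same $\lambda$ and zero mass. The set $\cK_E$ is contained in its massless counterpart. By the case just proved and Proposition~\ref{p:pert}(1),(2), the flow $\Psi^0$ obeys a global $W$ bound, and $\nrm{\ud\Psi^0_t(u)v}_{Z(\R)}\lesssim\nrm v_X$ for $u\in\cK_E\cap\cH^\infty$. Apply \eqref{e:Al} with this flow and the error $(0,0,0,-m^2\phi)$. We get
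\[
\nrm\phi_{W[I]}\lesssim1+m^2\nrm\phi_{L^1L^2[I]}\lesssim1+m|I| .
\]
Splitting time into intervals of length $1/m$ and using \eqref{e:interp} gives \eqref{e:main}. Global existence follows again from Proposition~\ref{p:pert}(3). \qed

\section{Proof of unconditional global well-posedness}\label{s:proof}
So far $\Psi$ is defined on classical data in $\bigcup_{E<E_\lambda}\cK_E$. We need two more lemmas in order to pass to general weak solutions.

\subsection{Weak limits}
\begin{lemma}\label{l:weak}
Let $u_n\in\cK_E$ and $u_n\rightharpoonup u$ in $\cH_m$. Then $V(u_n)\to V(u)$ as distributions, $u\in\cK_E$, and for some $c_0=c_0(E,\lambda)>0$,
\[
\cE(u_n)\geq\cE(u)+c_0\nrm{u_n-u}_{\cH_m}^2-o(1).
\]
\end{lemma}

\begin{proof}
By Rellich's theorem, $a_n$ and $f_n$ converge in $L^s_{loc}$ for $s<4$. Hence $A_{0,n}$ converges weakly in $\dot H^1$, and so also in $L^s_{loc}$. This gives the convergence of $V(u_n)$, and the weak $L^2$ convergence of $\mathbf w_n$ to $\mathbf w:=(\nabla a,p,\nabla A_0,(\nabla+ia)f,g,mf)$. By the Brezis--Lieb lemma \cite{BL},
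\[
\cE(u_n)-\cE(u)=\tfrac12\nrm{\mathbf w_n-\mathbf w}_{L^2}^2+\tfrac\lambda4\nrm{f_n-f}_{L^4}^4+o(1),\qquad\lambda_-\nrm{f_n-f}_{L^4}^2\leq\sS+o(1).
\]
Since $(a_n-a)f\to0$ in $L^2$, we have
\[
\sS\nrm{f_n-f}_{L^4}^2\leq\nrm{(\nabla+ia_n)(f_n-f)}_{L^2}^2\leq\nrm{\mathbf w_n-\mathbf w}_{L^2}^2+o(1).
\]
Therefore $\cE(u_n)-\cE(u)\geq\frac14\nrm{\mathbf w_n-\mathbf w}_{L^2}^2-o(1)$, and $\nrm{u_n-u}_{\cH_m}\lesssim\nrm{\mathbf w_n-\mathbf w}_{L^2}+o(1)$. Finally $u\in\cK_E$, by the energy inequality just proved, \eqref{e:trap} and weak lower semicontinuity of the $L^4$ norm.
\end{proof}

Global weak solutions with values in $\cK_E$ are equicontinuous for the weak topology, by \eqref{e:CG}. So any sequence of them has a subsequence that converges weakly, locally uniformly in time. By Lemma~\ref{l:weak} the limit is again such a solution. The bound \eqref{e:main} passes to the limit.

\subsection{Frequency truncation and duality}
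Call a weak solution $u$ on a compact interval $I$ \emph{regularizable} if there is $E'<E_\lambda$ such that $\Pi_nu(t)\in\cK_{E'}$ for all $t\in I$ and all large $n$. For $\lambda\geq0$ every weak solution has this property. For any $\lambda$, so does every $u\in C(I;\cH_m)$ with values in $\cK_E$.

\begin{lemma}\label{l:dual}
Let $u$ be a weak solution on a compact interval $I$, and let $s,t\in I$.
\begin{enumerate}
\item If $u$ is regularizable, then $\Psi_{t-s}\Pi_nu(s)\rightharpoonup u(t)$. Consequently its energy is constant, and two regularizable solutions that agree at one time coincide.
\item If $\phi\in L^3L^6[I]$, then $u\in C(I;\cH_m)$. Moreover, with a constant depending only on $\nrm u_{L^\infty\cH}$,
\begin{equation}\label{e:star}
\nrm{u(t)-\Phi_{t-s}u(s)}_X\lesssim\nrm{G(\phi)}_{L^1L^2[s,t]} .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $u_n=\Pi_nu$ is Lipschitz with values in every Sobolev space, and
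\[
\rd_tu_n-V(u_n)=e_n:=\Pi_n\Vnl(u)-\Vnl(\Pi_nu).
\]
The map $\Vnl:\cH\to\cH^-$ is continuous and bounded on bounded sets. So $e_n\to0$ in $L^1(I;\cH^-)$ by dominated convergence.

Let $z\in\cH$ be a Schwartz function whose Fourier support is compact and avoids the origin. Formula \eqref{e:Al} and the conservation of $\Omega$ give
\[
\Omega\big(u_n(t)-\Psi_{t-s}u_n(s),z\big)=\int_s^t\Omega\Big(e_n(t'),\ \ud\Psi_{t'-t}\big(\Psi_{t-t'}u_n(t')\big)z\Big)\ud t'.
\]
By Theorem~\ref{t:apriori} and Proposition~\ref{p:pert}(2), the second argument on the right is bounded in $\cH$ by $C\nrm z_{X_m}$, uniformly in $n$ and $t'$. So the integral tends to zero. The sequence $\Psi_{t-s}u_n(s)$ is bounded in $\cH_m$, and the functionals $\Omega(\cdot,z)$ are dense in the dual. This proves the weak convergence in (1). Lemma~\ref{l:weak} then gives $\cE(u(t))\leq\cE(u(s))$, and we may exchange $s$ and $t$.

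For (2), argue in the same way with the flow $\Phi$. The error is now $e_n^0+\Pi_n\mathbf G(u)$, where $e_n^0$ is defined as above with $\lambda=0$. The contribution of $e_n^0$ tends weakly to zero. By Theorem~\ref{t:var}, the contribution of $\Pi_n\mathbf G(u)$ is bounded in $X$ by the right-hand side of \eqref{e:star}. Since $\Phi_{t-s}u_n(s)\to\Phi_{t-s}u(s)$ in $\cH$, weak lower semicontinuity gives \eqref{e:star}. Letting $t\to s$ shows that $u\in C(I;\cH)$. If $m>0$, then also $f\in C(I;L^2)$, because $\rd_tf\in L^\infty L^2$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $E'\in(E,E_\lambda)$. By \eqref{e:trap} there is $\sigma>0$ such that every point of $\cH_m$ within distance $3\sigma$ of $\cK_E$ belongs to $\cK_{E'}$.

\pfstep{Step 1: Existence}
Let $u_0\in\cK_E$. For large $n$, the solutions $\Psi_t\Pi_nu_0$ are global by Theorem~\ref{t:apriori}. A weak limit $u$ of a subsequence is a global weak solution with data $u_0$. It obeys \eqref{e:main}, and it takes values in $\cK_E$ by Lemma~\ref{l:weak}. By Lemma~\ref{l:dual}(2) it is continuous, hence regularizable on compact intervals. By Lemma~\ref{l:dual}(1) its energy is constant, and it is the only continuous solution in $\cK_E$ with data $u_0$. We set $\Psi_tu_0=u(t)$. This defines a flow on $\cK_E$ that extends the classical one.

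\pfstep{Step 2: Continuous dependence}
Let $(t_n,u_{0,n})\to(t,u_0)$ in $\R\times\cK_E$. Any weak limit of the solutions with data $u_{0,n}$ obeys \eqref{e:main}. It is therefore continuous, and equals the trajectory of $u_0$. Thus $\Psi_{t_n}u_{0,n}\rightharpoonup\Psi_tu_0$. The energies converge, so the convergence is strong by Lemma~\ref{l:weak}. This proves (1). It also shows that charge conservation, and with it the full system \eqref{MKG}, passes from classical solutions to all trajectories.

\pfstep{Step 3: Uniqueness}
For $\lambda\geq0$, part (2) is Lemma~\ref{l:dual}(1). Let $\lambda<0$, and let $u$ be a weak solution on $I$ with values in $\cK_E$. As in \cite{CHS}, choose $t_0\in I$ with
\[
\cE(u(t_0))>\sup_{t\in I}\cE(u(t))-c_0\sigma^2 .
\]
The set $O=\{t\in I:u(t)=\Psi_{t-t_0}u(t_0)\}$ is closed in $I$ by weak continuity. If $t_1\in O$, then $\cE(u(t_1))=\cE(u(t_0))$. Lemma~\ref{l:weak} therefore gives $\nrm{u(t)-u(t_1)}_{\cH_m}\leq2\sigma$ for $t$ near $t_1$. For those $t$ and all large $n$, the point $\Pi_nu(t)$ is within $3\sigma$ of $u(t_1)$. So $u$ is regularizable near $t_1$, and $O$ is open by Lemma~\ref{l:dual}(1). Hence $O=I$.

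\pfstep{Step 4: Scattering}
If $m=0$, then $G(\phi)\in L^1L^2(\R^{1+4})$ by \eqref{e:main}. By \eqref{e:Lip} and \eqref{e:star},
\[
\nrm{\Phi_{-t}u(t)-\Phi_{-s}u(s)}_X\lesssim\nrm{G(\phi)}_{L^1L^2[s,t]} .
\]
So there are $u_\pm\in\cH$ with $\nrm{\Phi_{-t}u(t)-u_\pm}_X\to0$ as $t\to\pm\infty$. Applying \eqref{e:Lip} once more gives $\nrm{u(t)-\Phi_tu_\pm}_X\to0$, which implies (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gauge}]
Put $A^C_\beta=\Delta^{-1}\sum_{\ell=1}^4\rd_\ell F_{\ell\beta}$. Then $A^C\in L^\infty\dot H^1$ and $\operatorname{div}A^C_x=0$. Since $\ud F=0$, we also have $\ud A^C=F$. Hence $A-A^C=\ud\chi$ for some $\chi\in H^1_{loc}$.

By \cite[Lemma 6.8]{OT3}, the pair $(A^C,e^{i\chi}\phi)$ again solves \eqref{MKG} in the sense of distributions. The proof there is unaffected by the term $G(\phi)\in L^1_{loc}$, which is gauge covariant. Now $\rd_tA^C_j=F_{0j}+\rd_jA^C_0$ and $\nabla(e^{i\chi}\phi)=e^{i\chi}(\D_x\phi-iA^C_x\phi)$ belong to $L^\infty L^2$. So the associated $u$ lies in $L^\infty\cH_m$. The Gauss equation identifies $A^C_0$ with $\Delta^{-1}\Im(\bar fg)$. Applying $\cP$ to the spatial Maxwell equations, we find that $u$ solves \eqref{e:CG}. The corollary now follows from Theorem~\ref{t:main}(2).
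\end{proof}

\end{document}
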